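\documentclass[centertags,12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\def\F{{\mathbb F}}
\def\L{{\mathbb L}}
\def\E{{\mathbb E}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\Gm{{\mathbb G}_m}
\def\Ql{\overline{\mathbb Q}_\ell}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\h{{\mathfrak h}}
\def\g{{\mathfrak g}}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Out}{Out}

\begin{document}

\title[Independence of the angles of Kloosterman sums]{On the independence of the angles of Kloosterman sums and other exponential sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
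We determine all multiplicative relations among the Frobenius eigenvalues of the Kloosterman sums of rank at most $R$ over $\F_{p^e}$, when $p$ is large in terms of $R$ and $e$: there are only the obvious ones. No parameter is excluded, and all parameters are treated at once. This was previously known for almost all short tuples of parameters. In rank two we show, for every odd $p$, that sums with distinct values have independent angles. We also prove independence for character sums of Sidon--Morse polynomials. The results for large $p$ come from a general theorem: in a family of additive character sums, every Frobenius element over the prime field generates a torus as large as the geometric monodromy group allows.
\end{abstract}

\maketitle

\section{Introduction}

Fix an odd prime $p$ and a power $q=p^e$. Write $\zeta_p=e^{2\pi i/p}$ and $\psi(x)=\zeta_p^x$, and let $\Tr$ be the trace to $\F_p$. For $r\ge2$ and $a\in\F_q^*$, the Kloosterman sums of rank $r$ over the extensions of $\F_q$ are
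\[
 K_{r,q^n}(a)=\sum_{\substack{x_1,\dots,x_r\in\F_{q^n}\\ x_1\cdots x_r=a}}\psi(\Tr(x_1+\dots+x_r)).
\]
The classical sum is $K_{q^n}(a)=K_{2,q^n}(a)$. By Deligne~\cite{D1} there are complex numbers $u_{r,1}(a),\dots,u_{r,r}(a)$, of absolute value $1$ and with product $1$, such that
\begin{equation}\label{e:roots}
 K_{r,q^n}(a)=(-1)^{r-1}q^{n(r-1)/2}\sum_{j=1}^r u_{r,j}(a)^n\qquad(n\ge1).
\end{equation}
We call them the \emph{roots} of the sum, and their arguments its \emph{angles}.

The subfield conjecture, completed by Moisio~\cite{M} after work of Shparlinski~\cite{S} and of Lison\v ek and Moisio, says in odd characteristic that $K_{q^n}(a)\ne-1$ for $n>1$. For $p>3$ the case $n=1$ was added in~\cite{KRV}. This rules out one equation for one sequence. To know which algebraic equations the sequences~\eqref{e:roots} can satisfy, or how they are jointly distributed, one has to know the multiplicative relations among the roots (see~\cite{AS,PG}). The expectation that there are no unforced relations is the function field form of the linear independence hypothesis for zeros of $L$-functions.

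Some relations are forced. The roots at $a^p$ are those at $a$, and the roots at $(-1)^ra$ are their inverses. So let $A_r$ be a set of representatives for the orbits on $\F_q^*$ of the group generated by $a\mapsto a^p$ and $a\mapsto(-1)^ra$. Call $(r,a)$ \emph{real} if $(-1)^ra$ is conjugate to $a$ over $\F_p$. In that case we number the roots so that $u_{r,j}(a)u_{r,r+1-j}(a)=1$. Put
\[
 d(r,a)=\begin{cases}\lfloor r/2\rfloor&\text{if $(r,a)$ is real},\\ r-1&\text{otherwise}.\end{cases}
\]
Every root is then a monomial in the $u_{r,j}(a)$ with $a\in A_r$ and $j\le d(r,a)$.

The strongest earlier result known to us is due to Perret-Gentil. It rests on the large sieve method of Kowalski~\cite{Ko}.

\begin{thm}[{\rm\cite{PG}}]\label{t:PG}
Let $p>5$, and fix $r$ and $k$. There is $\eta>0$ such that, for all but a proportion $O(q^{-\eta})$ of the tuples $(a_1,\dots,a_k)\in(\F_q^*)^k$, the roots $u_{r,j}(a_i)$ with $j\le d(r,a_i)$ are multiplicatively independent.
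\end{thm}

A version in~\cite{PG} allows $k=o(\sqrt{\log q})$. The sieve says nothing about a given parameter, and it does not reach the whole family. Our aim is to remove both limitations. In rank two this can be done over every field. Write $K_q(a)=-2\sqrt q\cos\theta(a)$ with $0\le\theta(a)\le\pi$.

\begin{thm}\label{t:two}
If $K_q(a_1),\dots,K_q(a_k)$ are distinct, then $\pi,\theta(a_1),\dots,\theta(a_k)$ are linearly independent over $\Q$. In particular, for $q=p$ the numbers $\pi,\theta(1),\dots,\theta(p-1)$ are linearly independent over $\Q$.
\end{thm}

In arbitrary rank we prove the following.

\begin{thm}\label{t:kl}
For all $R\ge2$ and $e\ge1$ there is $p_0(R,e)$ such that, for $p>p_0(R,e)$ and $q=p^e$, the numbers
\[
 u_{r,j}(a)\qquad(2\le r\le R,\quad a\in A_r,\quad 1\le j\le d(r,a))
\]
are multiplicatively independent.
\end{thm}

The method also applies to polynomials. For $f\in\F_p[x]$ of degree $d$, with $3\le d<p$, Weil's theorem gives
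\[
 \sum_{x\in\F_{p^n}}\psi(\Tr f(x))=-p^{n/2}\sum_{j=1}^{d-1}u_j(f)^n,\qquad |u_j(f)|=1.
\]
We call $f$ \emph{Sidon--Morse} if it has $d-1$ distinct critical values in $\overline\F_p$, and $v_1+v_2=v_3+v_4$ holds among them only when $v_1\in\{v_3,v_4\}$. This is essentially the non-symmetric case of the definition in~\cite{KS}, and it holds for generic $f$. We call $f$ and $g$ \emph{equivalent} if $g(x)=\pm f(bx+c)+c'$ with $b,c,c'\in\overline\F_p$. Equivalent polynomials have the same roots up to inversion and roots of unity.

\begin{thm}\label{t:poly}
For every $d$ there is $p_0(d)$ with the following property. Let $p>p_0(d)$, and let $f_1,\dots,f_k\in\F_p[x]$ be any number of pairwise inequivalent Sidon--Morse polynomials of degrees between $3$ and $d$. Then $\prod_{i,j}u_j(f_i)^{m_{ij}}$ is a root of unity if and only if, for each $i$, the integer $m_{ij}$ does not depend on $j$.
\end{thm}

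Theorems~\ref{t:kl} and~\ref{t:poly} follow from one general statement. Fix a prime $\ell\ne p$ and identify $\Ql$ with $\C$. For $s\in\F_p^*$ let $\sigma_s$ be the automorphism $\zeta_p\mapsto\zeta_p^s$ of $\L=\Q(\zeta_p)$. Let $C$ be a positive integer. By an \emph{exponential sheaf of complexity at most $C$} we mean a semisimple lisse $\Ql$-sheaf on $\Gm$ over $\F_p$, pure of an integer weight $w\ge0$, such that
\begin{itemize}
\item[(i)] its rank, its weight, and its breaks at $0$ and $\infty$ are at most $C$;
\item[(ii)] the characteristic polynomial $P_t$ of Frobenius at $t\in\F_p^*$ has coefficients in $\Z[\zeta_p]$, and $\sigma_sP_t=P_{st}$ for all $s,t\in\F_p^*$.
\end{itemize}
Condition (ii) holds whenever the traces over the extensions of $\F_p$ are, up to sign, the sums $\sum_x\psi(\Tr(tf(x)))$ for a function $f$ on a variety. We always normalize such a sheaf to weight $0$, dividing Frobenius by $p^{w/2}$.

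\begin{thm}\label{t:main}
For every $C$ there is $p_1(C)$ with the following property. Let $p>p_1(C)$, and let $\cF$ be a direct sum of any finite number of exponential sheaves of complexity at most $C$. Let $G$ be the identity component of its geometric monodromy group, and let $g$ be the semisimple part of Frobenius at any $t\in\F_p^*$. Then the Zariski closure of $\langle g\rangle$ contains the identity component of the centralizer of $g$ in $G$.

Moreover, the rank of the multiplicative group generated by the eigenvalues of $g$ is at least the number of orbits of $g$ on the vertices of the Dynkin diagram of $G$.
\end{thm}

For example, if $g\in G$, then $g$ generates a Zariski dense subgroup of a maximal torus. Serre's theory of Frobenius tori gives conclusions of this kind for most points (see~\cite[\S7]{Ko}). Here they hold for every $t\in\F_p^*$.

We record two consequences. The first extends the finiteness part of the subfield conjecture to every polynomial equation.

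\begin{cor}\label{c:subfield}
Let $(r_1,a_1),\dots,(r_k,a_k)$ be distinct pairs as in Theorem~\ref{t:kl}, or let all $r_i=2$ with the $a_i$ as in Theorem~\ref{t:two}. If $P$ is a nonzero complex polynomial, then
\[
 P\bigl(q^n,K_{r_1,q^n}(a_1),\dots,K_{r_k,q^n}(a_k)\bigr)=0
\]
for only finitely many $n$.
\end{cor}

\begin{cor}\label{c:simple}
Let $f\in\F_p[x]$ be Sidon--Morse of degree $d\ge4$, with $p>p_0(d)$. Then $\prod_j(T-\sqrt p\,u_j(f))$ is irreducible over $\Q(\zeta_p)$. If in addition no map $v\mapsto tv+c$ with $t\ne1$ permutes the critical values of $f$, then the Jacobian of $y^p-y=f(x)$ is absolutely simple.
\end{cor}

The proof of Theorem~\ref{t:main} starts from the fact that only one prime of $\Q(\zeta_p)$ lies above $p$. This bounds multiplicities in the Galois module spanned by the roots, and so all relations follow from relations involving boundedly many summands. A height bound of Amoroso and Zannier~\cite{AZ} then shows that the exponents may be taken smaller than a power of $\log p$. Galois conjugation carries a relation from one point of $\F_p^*$ to all the others, whereas by Deligne's theorem an unforced relation with such small exponents can hold at few points only.

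Playing Galois conjugation against monodromy is the idea behind Fisher's theorem~\cite{F} on the distinctness of Kloosterman sums. The description of relations among Weil numbers by valuations and Galois modules is well established; see~\cite{DKZ}. Theorem~\ref{t:two} is modelled on a result of Spie\ss~\cite{Sp} for elliptic curves.

\begin{rem}
Theorem~\ref{t:kl} does not cover fixed $p$ and growing $e$, where Theorem~\ref{t:PG} still applies. Some restriction is needed: for $p=3$ the sums $K_q(a)$ are integers of size at most $2\sqrt q$, so many of them coincide. For $R=2$, Theorem~\ref{t:two} shows that the conclusion of Theorem~\ref{t:kl} is equivalent to the distinctness of the $K_q(a)$, $a\in A_2$. This is known for $p>(2\cdot4^e+1)^2$ by~\cite{F}, and in further cases by~\cite{W}.
\end{rem}

\section{Proof of Theorem~\ref{t:two}}

Let $\L^+=\Q(\zeta_p+\zeta_p^{-1})$, and let $\mathfrak p$ be its unique prime above $p$. As in~\cite{M}, we have $\sigma_sK_q(a)=K_q(s^2a)$ and $K_q(a)\equiv-1\pmod{\mathfrak p}$. The number $\alpha_a=\sqrt q\,e^{i\theta(a)}$ is a zero of
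\[
 T^2+K_q(a)T+q\equiv T(T-1)\pmod{\mathfrak p},
\]
and all its conjugates have absolute value $\sqrt q$. The discriminant is nonzero, so $\alpha_a$ is not real and $\E_a=\L^+(\alpha_a)$ is a quadratic extension. By Hensel's lemma $\mathfrak p$ splits in $\E_a$ as $\mathfrak P\overline{\mathfrak P}$, where $(\alpha_a)$ is the $\mathfrak P$-part of $(q)$ and $\alpha_a\equiv1\pmod{\overline{\mathfrak P}}$.

Suppose that $\E_a=\E_b$. Then one of $\alpha_b,\bar\alpha_b$, say $\beta$, generates the same ideal as $\alpha_a$ and is congruent to $1$ modulo $\overline{\mathfrak P}$. By Kronecker's theorem $\alpha_a/\beta$ is a root of unity, and by the congruence its order is a power of $p$. If it were not $1$, we would have $\E_a=\Q(\zeta_p)$, in which $\mathfrak p$ ramifies. Hence $\alpha_a=\beta$ and $K_q(a)=K_q(b)$.

The fields $\E_{a_1},\dots,\E_{a_k}$ are therefore distinct. The number $e^{2i\theta(a)}=\alpha_a/\bar\alpha_a$ is not a unit, so it defines a nonzero vector of $\overline\Q^*\otimes\Q$. The group $\Gal(\overline\Q/\L^+)$ acts on this vector through the quadratic character of $\E_a$. Eigenvectors for distinct characters are linearly independent, and this proves the first assertion.

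Finally let $q=p$. If $K_p(a)=K_p(b)$, then $x+a/x$ and $x+b/x$ take each value equally often on $\F_p^*$. For $p>3$ we have $\sum_x(x+a/x)^2=-2a$ in $\F_p$, so $a=b$. For $p=3$ the two sums are $-1$ and $2$.\qed

\begin{rem}
It follows that the Tate conjecture holds for every product of curves $y^p-y=x+a_i/x$ over $\F_q$. Indeed, the cohomology ring is generated by $H^1$, on which Frobenius is semisimple with eigenvalues of the form $\alpha_a,\bar\alpha_a$. By Theorem~\ref{t:two}, a product of such eigenvalues is a power of $q$ only if they fall into conjugate pairs. So all Tate classes are generated by those of degree two, which are algebraic by~\cite{T}.
\end{rem}

\section{Proof of Theorem~\ref{t:main}}

Let $\cF$ be a semisimple lisse sheaf of rank $N$ on $\Gm$ over $\F_p$, pure of weight $0$. We use the usual compact form of its monodromy (see~\cite[\S\S1.3, 2.2, 3.5]{D2} and~\cite[Ch.~3]{K1}). The arithmetic and geometric monodromy groups $G_{\rm ar}\supset G_{\rm geo}$ are reductive, their quotient is abelian, and $G=G_{\rm geo}^0$ is semisimple. Let $\Gamma\subset U(N)$ be a maximal compact subgroup of $G_{\rm ar}$. Put $\Gamma'=\Gamma\cap G_{\rm geo}$, let $H$ be the identity component of $\Gamma'$, and let $\h=\Lie H$. The semisimple part of Frobenius at $t\in\F_p^*$ is conjugate in $G_{\rm ar}$ to an element $\Theta_t\in\Gamma$. All the $\Theta_t$ lie in one coset $\Gamma'\gamma$.

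For $g\in\Gamma$ let $S(g)$ be a maximal torus of the centralizer $Z_H(g)$, and put $\rho(g)=\dim S(g)$. Let $T_t$ be the closure of $\langle\Theta_t\rangle$. We call $t$ \emph{good} if $S(\Theta_t)\subset T_t$. Since $Z_H(\Theta_t)$ centralizes $T_t$, the group $T_t$ then contains every maximal torus of $Z_H(\Theta_t)$, and hence its identity component. Taking Zariski closures gives the first assertion of Theorem~\ref{t:main} at $t$. So our task is to show that every $t$ is good.

Choose a basis in which $S(\Theta_t)$ and $\Theta_t$ are diagonal, and let $u(t)=(u_1(t),\dots,u_N(t))$ be the diagonal of $\Theta_t$. For $m\in\Z^N$ write $u^m=\prod u_j^{m_j}$ and $|m|=\max|m_j|$. We call $m$ a \emph{relation at $t$} if $u(t)^m$ is a root of unity. The group $T_t$ is the common kernel of the characters $m$ with $u(t)^m=1$. As $S(\Theta_t)$ is connected, we obtain the following criterion:
\begin{equation}\label{e:good}
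 \text{$t$ is good}\iff\text{every relation at $t$ is trivial on $S(\Theta_t)$.}
\end{equation}
It is enough to test relations that span all the others over $\Q$.

\subsection*{Relations are short and small}
In the next two lemmas $\cF=\bigoplus_{i\in I}\cF_i$ is as in Theorem~\ref{t:main}, and the basis respects this decomposition. Let $\alpha$ be a zero of one of the polynomials $P_t$. By (ii), $\alpha$ is an algebraic integer and all its conjugates have absolute value $p^{w/2}$. Since $\alpha\bar\alpha=p^w$, it is a unit outside $p$.

\begin{lemma}\label{l:short}
The relations at $t$ are spanned over $\Q$ by relations that involve at most $C^2+1$ of the summands $\cF_i$.
\end{lemma}

\begin{proof}
The numbers $u_j(t)^2$ generate a Galois extension $\E$ of $\L$, with group $\Delta$ say. Let $X_i\subset\E^*\otimes\Q$ be spanned by those that come from $\cF_i$. It is a $\Delta$-module of dimension at most $C$. Put $X=\sum_iX_i$.

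By Kronecker's theorem, the valuations at the primes of $\E$ above $p$ embed $X$ in the permutation module on these primes. Only one prime of $\L$ lies above $p$, so $\Delta$ permutes them transitively. Hence $X$ embeds in the regular representation of $\Delta$.

Extend scalars to $\C$, and let $\tau$ be an irreducible constituent of $X$. It occurs in some $X_i$, so $\dim\tau\le C$. Its multiplicity in $X$ is at most $\dim\tau$. Thus the isotypic component $X^\tau$ has dimension at most $C^2$. Choose bases of the $X_i^\tau$. The linear dependencies among these vectors in $X^\tau$ are spanned by the minimal ones, and each of those involves at most $C^2+1$ vectors.

Summing over $\tau$, we see that the kernel of $\bigoplus_iX_i\to X$ is the sum of the kernels of its restrictions to at most $C^2+1$ summands. This holds over $\C$, and hence over $\Q$. The space spanned by the relations is the inverse image of this kernel under $\Q^N\to\bigoplus_iX_i$. That map is a direct sum of surjections, and the lemma follows.
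\end{proof}

Suppose that $t$ is good for each partial sum $\cF_J=\bigoplus_{i\in J}\cF_i$ with $|J|\le C^2+1$. The projections of $\Gamma$, $H$ and $\Theta_t$ are the corresponding objects for $\cF_J$. The projection of $S(\Theta_t)$ is a torus centralizing that of $\Theta_t$, so it lies in the closed group generated by the latter. Every relation supported on $J$ is therefore trivial on $S(\Theta_t)$. By Lemma~\ref{l:short} and~\eqref{e:good}, $t$ is good for $\cF$.

In proving that all $t$ are good, \emph{we may thus assume that $N\le C(C^2+1)$}. From now on implied constants depend only on $C$, and $p$ is large in terms of $C$. Let $h$ denote the absolute logarithmic Weil height.

\begin{thm}[{\rm\cite{AZ}}]\label{t:AZ}
For every $D$ there is $\eta(D)>0$ such that $h(\xi)\ge\eta(D)$ for every nonzero algebraic number $\xi$ that is not a root of unity and has degree at most $D$ over some abelian extension of $\Q$.
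\end{thm}

The first half of the next proof is a standard use of Dirichlet's theorem; compare~\cite{LP}.

\begin{lemma}\label{l:small}
There are $k\le N$, vectors $m_1,\dots,m_k\in\Z^N$ with $|m_i|\ll(\log p)^N$, and $c_1,\dots,c_k\in\F_p$ with the following property. For every $t\in\F_p^*$ the eigenvalues can be numbered so that the $m_i$ form a $\Q$-basis of the relations at $t$, and $u(t)^{m_i}=\psi(c_it)$. In particular, $\dim T_t=N-k$ for all $t$.
\end{lemma}

\begin{proof}
Put $u=u(1)$. The field $\L(u_1,\dots,u_N)$ has degree at most $D=2\cdot N!$ over $\L$, and $h(u_j)\le C\log p$. Let $Q\ge2$ be the least integer with $Q>NC\log p/\eta(D)$.

Let $m^*$ be a nonzero relation with minimal support, and put $x=m^*/|m^*|$. By Dirichlet's theorem there are an integer $1\le b\le Q^N$ and $m\in\Z^N$ with $|m-bx|\le1/Q$. Then $m\ne0$, and its support lies in that of $m^*$. The height is a norm on $\overline\Q^*\otimes\Q$, where $u^{bx}$ is trivial. Therefore
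\[
 h(u^m)=h(u^{m-bx})\le NC\log p/Q<\eta(D).
\]
By Theorem~\ref{t:AZ}, $m$ is a relation, and by minimality it is proportional to $m^*$. Relations with minimal support span all relations. So there is a $\Q$-basis $m_1,\dots,m_k$ with $|m_i|\le Q^N+1$.

For $p>D$, an extension of $\L$ of degree at most $D$ contains no root of unity of order $p^2$. Its roots of unity of order prime to $p$ have order bounded in terms of $D$. After multiplying the $m_i$ by an even integer depending only on $D$, we thus have $u^{m_i}=\psi(c_i)$ with $c_i\in\F_p$. Finally, extend $\sigma_t$ to $\overline\Q$. By (ii), it sends $u_j$ to $\pm u_j(t)$ for a suitable numbering. This gives the assertions at $t$.
\end{proof}

\subsection*{Unforced relations are rare}
The following is a weak form of Weyl's integration formula for a disconnected group (compare~\cite[IV.4]{BD}). We include a proof. All Haar measures have total mass $1$.

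\begin{lemma}\label{l:weyl}
Let $g\in\Gamma$ and $S=S(g)$. Every element of $Hg$ is conjugate under $H$ to an element of $Sg$, and $\rho$ is constant on $Hg$. If $\phi\ge0$ is continuous on $Hg$ and invariant under conjugation by $H$, then
\[
 \int_H\phi(yg)\,dy\le2^{\dim H}\int_S\phi(sg)\,ds.
\]
\end{lemma}

\begin{proof}
Give $\Gamma$ a bi-invariant Riemannian metric, and let $x\in Hg$. The group $H$ acts isometrically on $Hg$ by conjugation. So the distance in $Hg$ between the orbits of $g$ and $x$ is attained along a geodesic from $g$ to $\exp(Y)g$, with initial velocity $Y\in\h$. This geodesic is perpendicular to the orbit of $g$. Hence $Y\perp(1-\Ad g)\h$, which means that $\Ad g$ fixes $Y$. After conjugating by an element of $Z_H(g)$ we have $Y\in\Lie S$. This proves the first claim. Since $S$ centralizes $Sg$, it follows that $\rho(x)\ge\rho(g)$, and equality holds by symmetry.

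The map $H/S\times S\to Hg$, $(yS,s)\mapsto ysgy^{-1}$, is thus onto. Its Jacobian is the absolute value of the determinant of $1-\Ad(sg)$ on $\h/\Lie S$, which is at most $2^{\dim H}$. Changing variables gives the inequality.
\end{proof}

Consequently $\rho$ is a class function on the image $\Omega$ of $\Gamma$ in $\Out(\h)$. The group $\Omega$ permutes the vertices of the Dynkin diagram faithfully, so $|\Omega|\le N!$. Some element of $Hg$ acts on $\h$ as a diagram automorphism, and it fixes a subspace of a Cartan subalgebra whose dimension is the number of orbits. Hence, for any $N$,
\begin{equation}\label{e:dynkin}
 \rho(g)\ge\#\{\text{orbits of $g$ on the vertices of the Dynkin diagram}\}.
\end{equation}

For a finite linear combination $\phi=\sum c_\Lambda\chi_\Lambda$ of irreducible characters of $\Gamma$, put $\|\phi\|=\sum|c_\Lambda|\dim\Lambda$. This norm is submultiplicative. The next two statements apply to any semisimple lisse sheaf of weight $0$ whose rank and breaks are bounded in terms of $C$.

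\begin{thm}[{\rm\cite{D2}; see \cite[3.6]{K1}}]\label{t:De}
For every such $\phi$,
\[
 \sum_{t\in\F_p^*}\phi(\Theta_t)=p\int_{\Gamma'}\phi(y\gamma)\,dy+O(\|\phi\|\sqrt p).
\]
\end{thm}

Here the main term is the contribution of $H^2_c$ to the trace formula. The sheaf attached to $\Lambda$ has no larger breaks than $\cF$, so its $H^1_c$ has dimension $O(\dim\Lambda)$. This accounts for the uniformity of the error term.

\begin{lemma}\label{l:rare}
Let $0\ne m\in\Z^N$, and let $M$ be a positive integer. Call $g\in\Gamma$ \emph{exceptional} if, in some basis in which $g$ and $S(g)$ are diagonal, $g^m=1$ but $m$ is not trivial on $S(g)$. Then
\[
 \#\{t\in\F_p^*:\Theta_t\text{ is exceptional}\}\ll p/M+(M|m|)^B\sqrt p,
\]
where $B$ depends only on $C$.
\end{lemma}

\begin{proof}
For $|z|=1$ put $F(z)=|1+z+\dots+z^{M-1}|^2/M^2$. Then $0\le F\le1$, $F(1)=1$, and $F$ has mean $1/M$. Define a class function on $U(N)$ by
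\[
 \Phi(g)=\sum_{\omega\in\mathfrak S_N}F(g^{\omega m}),
\]
where $g$ stands for its tuple of eigenvalues and $\omega m$ is the permuted vector. This is a symmetric Laurent polynomial with exponents at most $M|m|$ in absolute value, and $0\le\Phi\le N!$. So it is a combination, with coefficients bounded by $N!$, of characters of $U(N)$ whose highest weights have size at most $M|m|$. Weyl's dimension formula gives $\|\Phi\|\ll(M|m|)^{B/2}$ for a suitable $B$.

For $g\in\Gamma$ put $\Psi(g)=\int_H\Phi(yg)\,dy$. This averaging replaces the character of a representation of $\Gamma$ by that of its subrepresentation of $H$-invariants. Hence $\|\Psi\|\le\|\Phi\|$.

Fix $g\in\Gamma$ and a basis in which $g$ and $S=S(g)$ are diagonal. Let $\Phi_0$ be the sum of those terms $F(g^{\omega m})$ for which $\omega m$ is trivial on $S$. These terms are constant on $Sg$, and each of the others has mean $1/M$ on $Sg$. By Lemma~\ref{l:weyl} we have $\Phi\ge\Phi_0$ on all of $Hg$, and
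\[
 0\le\Psi(g)-\Phi_0\le\epsilon,\qquad\text{where }\epsilon=2^{N^2}N!/M.
\]
We may assume $\epsilon\le1/2$, since otherwise the lemma is trivial. The variance of $\Phi$ on $Hg$ satisfies
\[
 \int_H(\Phi-\Psi)^2(yg)\,dy\le\int_H(\Phi(yg)-\Phi_0)^2\,dy\le N!\,\epsilon.
\]
As $\Gamma'\gamma$ is a union of cosets of $H$, Theorem~\ref{t:De} yields
\[
 \sum_t(\Phi-\Psi)^2(\Theta_t)\ll p/M+(M|m|)^B\sqrt p.
\]
If $g$ is exceptional, use the basis from the definition. Then $\Phi(g)\ge\Phi_0+1$, so $(\Phi-\Psi)(g)\ge1/2$. The lemma follows.
\end{proof}

\medskip

\noindent{\it Proof of Theorem~\ref{t:main}}. We first show that most $t$ are good. Take $m_i$ and $c_i$ from Lemma~\ref{l:small}. If $t$ is not good, then by~\eqref{e:good} some $m_i$ is nontrivial on $S(\Theta_t)$. Add to $\cF$ the Artin--Schreier sheaf $\cL_{\psi(-c_it)}$. This summand has finite monodromy, so $H$ is unchanged and acts trivially on it. The new Frobenius element $(\Theta_t,\psi(-c_it))$ is exceptional for the vector $(m_i,1)$. We apply Lemma~\ref{l:rare} to these $k$ sheaves with $M=\lceil\log p\rceil$, and find that only $O(p/\log p)$ points are not good.

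Next we show that if one point is not good, then a positive proportion are not. Let $z$ be the dimension of the closed subgroup of $\Gamma/\Gamma'$ generated by $\gamma$. This subgroup is the image of every $T_t$, so by Lemma~\ref{l:small}
\[
 \dim(T_t\cap\Gamma')=N-k-z\qquad\text{for all }t.
\]
The identity component of $T_t\cap\Gamma'$ is a central torus of $Z_H(\Theta_t)$, so it lies in $S(\Theta_t)$. Therefore $t$ is good if and only if $\rho(\Theta_t)=N-k-z$.

Let $\phi$ be the indicator function of $\{g\in\Gamma:\rho(g)\ne N-k-z\}$. It is a class function on $\Omega$, so $\|\phi\|\le N!$. If some $t$ is not good, then $\phi$ has mean at least $1/N!$ on $\Gamma'\gamma$. By Theorem~\ref{t:De}, at least $p/N!-O(\sqrt p)$ points are then not good. For large $p$ this contradicts the first paragraph.

So every $t$ is good. By the reduction after Lemma~\ref{l:short}, this holds for any number of summands, which proves the first assertion. The group generated by the eigenvalues has rank $\dim T_t\ge\rho(\Theta_t)$, and the second assertion follows from~\eqref{e:dynkin}.\qed

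\section{Proofs of Theorems~\ref{t:kl} and~\ref{t:poly} and of the corollaries}

We need the following results of Deligne and Katz. Part (a) is the pullback of \cite[4.1.1, 10.4.5, 11.1]{K1} under $t\mapsto bt^r$. For part (b) see \cite[7.9.4, 7.9.6]{K2}, and also \cite[Theorem~6.3]{KS}.

\begin{thm}[{\rm\cite{D1,K1,K2}}]\label{t:Katz}
{\rm(a)} Let $p>r\ge2$ and $b\in\overline\F_p^{\,*}$. There is a lisse sheaf $\cG_{r,b}$ on $\Gm$ over $\F_p(b)$, of rank $r$ and pure of weight $r-1$, whose traces at $t$ are $(-1)^{r-1}$ times the Kloosterman sums of rank $r$ at $bt^r$. It is tame at $0$. Wild inertia at $\infty$ acts through the characters $\cL_{\psi(rvt)}$ with $v^r=b$. The geometric monodromy group is $Sp_r$ for even $r$ and $SL_r$ for odd $r$.

{\rm(b)} Let $f$ be Sidon--Morse of degree $d\ge3$, and let $p>2d-1$. The Fourier transform of $f_*\Ql/\Ql$ restricts to a lisse sheaf $\cG_f$ on $\Gm$, of rank $d-1$ and pure of weight $1$, with traces $-\sum_x\psi(\Tr(tf(x)))$. Inertia at $0$ acts through the $d-1$ nontrivial tame characters of order dividing $d$. Wild inertia at $\infty$ acts through the characters $\cL_{\psi(vt)}$, where $v$ runs over the critical values of $f$. The identity component of the geometric monodromy group is $SL_{d-1}$.
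\end{thm}

Suppose that $\cF$ is geometrically a direct sum of sheaves from Theorem~\ref{t:Katz}. For each summand $\cG$, exactly one simple ideal $\g(\cG)$ of $\Lie G$ acts nontrivially on $\cG$. The next lemma is a case of the Goursat--Kolchin--Ribet criterion~\cite[1.8]{K2}.

\begin{lemma}\label{l:goursat}
If $\g(\cG)=\g(\cG')$, then $\cG'$ is geometrically isomorphic to $\cL\otimes\cG$ or to $\cL\otimes\cG^\vee$, for some lisse sheaf $\cL$ of rank one.
\end{lemma}

\begin{proof}
Two of the algebras $\mathfrak{sl}_n$, $\mathfrak{sp}_n$ are isomorphic only if $n$ is the same for both. Their automorphisms take the standard representation to itself or to its dual. So, after replacing $\cG$ by its dual if necessary, $\cG$ and $\cG'$ are isomorphic irreducible representations of $G$. Take for $\cL$ the one-dimensional representation $\operatorname{Hom}_G(\cG,\cG')$ of $G_{\rm geo}$.
\end{proof}

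\medskip

\noindent{\it Proof of Theorem~\ref{t:kl}}. For $a\in A_r$ let $e_a=[\F_p(a):\F_p]$, and let $\cF_{r,a}$ be the direct image of $\cG_{r,a}$ on $\Gm$ over $\F_p$. Geometrically it is the sum of the $\cG_{r,b}$ over the $e_a$ conjugates $b$ of $a$, and Frobenius permutes these cyclically. Its characteristic polynomial at $t\in\F_p^*$ is that of $\cG_{r,a}$, evaluated at $T^{e_a}$. The automorphism $\sigma_s$ takes a Kloosterman sum at $b$ to the sum at $bs^r$. Hence $\cF_{r,a}$ is an exponential sheaf of complexity at most $Re$. The $e$th powers of its normalized eigenvalues at $t=1$ are the $u_{r,j}(a)$.

Let $\cF$ be the sum of all $\cF_{r,a}$ with $r\le R$ and $a\in A_r$. Suppose that $\g(\cG_{r,b})=\g(\cG_{r',b'})$. By Lemma~\ref{l:goursat}, $r=r'$. Comparing wild inertia at $\infty$, we see that $\{v:v^r=b'\}$ is a translate of $\pm\{v:v^r=b\}$. Each of these sets has sum zero and $p\nmid r$, so the translation is trivial. Thus $b'=b$ or $b'=(-1)^rb$. It follows that different pairs $(r,a)$ contribute disjoint parts of the Dynkin diagram of $G$, each stable under Frobenius.

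The part belonging to $(r,a)$ consists of copies of the diagram of $Sp_r$ if $r$ is even, and of $SL_r$ if $r$ is odd. Any automorphism has at least $\lfloor r/2\rfloor$ orbits on it. If $(r,a)$ is not real, then the conjugates $b$ of $a$ give $e_a$ distinct ideals $\mathfrak{sl}(\cG_{r,b})$. Frobenius permutes them cyclically. Its $e_a$th power preserves each $\cG_{r,b}$, and so acts on each ideal by an inner automorphism. There are then $r-1$ orbits.

In every case there are at least $d(r,a)$ orbits. By Theorem~\ref{t:main}, for large $p$ the group generated by all the roots has rank at least $\sum_{r,a}d(r,a)$. It is generated by the $\sum_{r,a}d(r,a)$ numbers listed in the theorem, so these are independent.\qed

\medskip

\noindent{\it Proof of Theorem~\ref{t:poly}}. If $\beta\in\Z[\zeta_p]$ and $\beta\bar\beta=p^j$, then $\beta/\bar\beta$ is a unit, because only one prime lies above $p$. By Kronecker's theorem,
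\begin{equation}\label{e:weil}
 \beta/p^{j/2}\text{ is a root of unity.}
\end{equation}
In particular each product $\prod_ju_j(f_i)$ is a root of unity. For the converse it suffices to show that the $u_j(f_i)$ generate a group of rank at least $\sum_i(\deg f_i-2)$. The $\cG_{f_i}$ are exponential sheaves of complexity at most $d$, and Frobenius acts on each $\mathfrak{sl}(\cG_{f_i})$ by an inner automorphism. So Theorem~\ref{t:main} gives this bound, provided that the ideals $\g(\cG_{f_i})$ are distinct.

Suppose that $\g(\cG_f)=\g(\cG_g)$. The dual of $\cG_f$ is geometrically $\cG_{-f}$. By Lemma~\ref{l:goursat}, after changing the sign of $f$ if necessary, we have $\cG_g\cong\cL\otimes\cG_f$. In particular $f$ and $g$ have the same degree $\delta$. On wild inertia at $\infty$, the sheaf $\cL$ agrees with $\cL_{\psi(ct)}$ for some $c\in\overline\F_p$. Replacing $f$ by $f+c$ makes $\cL$ tame at $\infty$.

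At $0$, multiplication by the character of $\cL$ permutes the nontrivial characters of order dividing $\delta$. So this character has order dividing $\delta$. It must be trivial, since otherwise its inverse would be sent to the trivial character. Thus $\cL$ is lisse on the affine line and tame at $\infty$, and hence geometrically trivial.

Fourier inversion now shows that $f_*\Ql/\Ql$ and $g_*\Ql/\Ql$ are geometrically isomorphic. So the monodromy actions of the covers $f$ and $g$ have the same permutation character. Both have image $\mathfrak S_\delta$, being transitive and generated by transpositions. They therefore differ by an automorphism of $\mathfrak S_\delta$ that preserves transpositions, and such an automorphism is inner. Hence the covers are isomorphic, which means that $g(x)=f(bx+c)$ for some $b,c\in\overline\F_p$. The original polynomials are thus equivalent, as required.\qed

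\medskip

\noindent{\it Proof of Corollary~\ref{c:subfield}}. Introduce a variable $y$ for $q^{n/2}$, and a variable for each $u_{r_i,j}(a_i)^n$ with $j\le d(r_i,a_i)$. By~\eqref{e:roots}, the arguments of $P$ become $y^2$ and expressions $y^{r_i-1}L_i$, where the $L_i$ are nonconstant Laurent polynomials in disjoint sets of variables. These arguments are algebraically independent, so $P$ becomes a nonzero Laurent polynomial.

By Theorem~\ref{t:two} or~\ref{t:kl}, this Laurent polynomial is evaluated at the $n$th powers of multiplicatively independent numbers. The result is a sum $\sum_\nu c_\nu\lambda_\nu^n$ with $c_\nu\ne0$, in which no quotient of two different $\lambda_\nu$ is a root of unity. By the Skolem--Mahler--Lech theorem it vanishes for only finitely many $n$.\qed

\medskip

\noindent{\it Proof of Corollary~\ref{c:simple}}. Apply~\eqref{e:weil} to the constant term of a monic factor over $\Q(\zeta_p)$. The product of the $u_j(f)$ belonging to that factor is then a root of unity. By Theorem~\ref{t:poly} the factor cannot be proper.

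The Frobenius eigenvalues of the Jacobian are the numbers $\sqrt p\,u_j(tf)$ with $t\in\F_p^*$. By the first part they are all conjugate over $\Q$. Under the additional hypothesis, the polynomials $tf$ with $1\le t\le(p-1)/2$ are pairwise inequivalent. The roots of $-tf$ are the inverses of those of $tf$. By Theorem~\ref{t:poly}, every nontrivial relation among the roots of these $(p-1)/2$ polynomials involves at least $d-1\ge3$ of them. Hence no quotient of two eigenvalues with different indices $(j,t)$ is a root of unity. Every power of Frobenius therefore has an irreducible characteristic polynomial over $\Q$, and the Jacobian is simple over every finite extension of $\F_p$.\qed

\end{document}
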